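\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newenvironment{pf}[1][]{\noindent{\sc Proof#1}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\e}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title{\bf Drift in phase space across all resonances\\ and the sharp diffusion time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract:}
We study a-priori unstable Hamiltonian systems in which $d$ rotators and a pendulum are coupled by a time periodic perturbation of size $\mu$. From the Poincar\'e--Melnikov primitive we build an explicit convex set of velocities. We prove that every curve of actions whose velocity stays in this set is followed by an orbit on the time scale $\mu^{-1}|\ln\mu|$. The curve may meet resonances of any order and multiplicity, and nothing is assumed on the dynamics there. For arbitrary smooth perturbations we also prove a speed limit with an explicit constant. In Arnold's example, with any number of rotators, the two bounds agree and give the exact asymptotics of the minimal diffusion time.
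\\[2mm]
Keywords: Arnold diffusion, diffusion time, resonances, averaging, separatrix map.
\\[1mm]
AMS subject classification: 37J40, 37J25, 70H08.

\section{Introduction and main results}

In a nearly integrable Hamiltonian system with more than two degrees of freedom the actions may change by a quantity of order one, however small the perturbation is. This phenomenon was discovered by Arnold \cite{Arn}. We study it for the a-priori unstable \cite{CG} Hamiltonians
\begin{equation}\label{ham}
\mathcal H_\mu=h(I)+P(w)+\mu f(I,x,w),\qquad P(w)=\frac{p^2}{2}+\cos q-1,
\end{equation}
where $I\in\R^d$, $x=(\varphi,t)\in\T^d\times\T$, $w=(q,p)\in\T\times\R$ and $\T=\R/2\pi\Z$. We ask along which curves, and how fast, $I$ can travel.

Berti, Biasco and Bolle \cite{BBB} took $h=|I|^2/2$ and a trigonometric polynomial $f$ of order $N$ in $x$. Developing the variational approach of Bessi \cite{Bs}, they proved that a curve is followed in time $O(\mu^{-1}|\ln\mu|)$ under two conditions: it avoids the resonances of order at most $N$, and along it the Poincar\'e--Melnikov primitive has a non-degenerate local minimum. They showed that this order of time cannot be lowered for analytic trigonometric polynomials. They also expected the drift to extend to the whole action space and to generic analytic perturbations.

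The strongest later results with a time estimate are those of Treschev, for $d=1$ \cite{T2} and away from strong resonances \cite{T3}, and of Davletshin and Treschev \cite{DT}, who cross simple strong resonances. The theorem of \cite{DT} gives the time $O(\mu^{-1}|\ln\mu|)$, with an unspecified constant, under a twist condition and a list of genericity conditions on $f\in C^r$, $r>d+3$. The curve must meet the strong resonances transversally and one at a time, and other curves are approximated by such ones. Drift through resonances without an optimal time estimate was obtained in \cite{CY,DLS1,DLS3,GLS}, and for generic analytic perturbations in \cite{CL,DZ}. Delshams and Schaefer \cite{DS} computed explicit constants for some special orbits of a model with two harmonics.

\medskip
In this paper we remove all conditions related to resonances and we determine the constants. Put $\omega=\nabla h$, $\Omega=(\omega,1)$, $\partial_\Omega=\Omega\cdot\nabla_x$ and $f_0=f|_{w=0}$. We assume that $h\in C^\infty$ satisfies
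\begin{itemize}
\item[(R)] for every ball $B$ there are $C,\alpha>0$ such that ${\rm meas}\{I\in B:|y\cdot\omega(I)-b|\le\lambda\}\le C\lambda^\alpha$ for all unit vectors $y$, all $b\in\R$ and all $\lambda>0$.
\end{itemize}
This holds under the twist condition $\det h''\neq0$. It also holds if $h$ is analytic and $\omega(\R^d)$ lies in no affine hyperplane. The separatrices of the pendulum are $w^\pm(s)=\pm(4\arctan e^s,\,2/\cosh s)$, and the Poincar\'e--Melnikov primitives are
\[
\Gamma^\pm(I,x)=-\int_\R (f-f_0)\big(I,x+\Omega(I)s,w^\pm(s)\big)\,ds,\qquad \Gamma:=\Gamma^+ .
\]
We call $x$ {\it transverse} (for $I$) if $\partial_\Omega\Gamma(I,x)=0\neq\partial_\Omega^2\Gamma(I,x)$. Writing $\langle\cdot\rangle$ for the mean over $\phi\in\T^d$, we define
\begin{gather*}
\ell(I,y)=\Big\langle\sup\Big(\{0\}\cup\big\{y\cdot\partial_\varphi\Gamma(I,x):\ x\in(\phi,0)+\R\,\Omega(I)\ \hbox{is transverse}\big\}\Big)\Big\rangle,\\
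\cA(I)=\{v\in\R^d:\ y\cdot v<\ell(I,y)\ \hbox{ for all }y\neq0\}.
\end{gather*}
If $\Omega(I)$ is non-resonant, $\cA(I)$ is simply the interior of the convex hull of $0$ and of the vectors $\partial_\varphi\Gamma(I,x)$ with $x$ transverse.

\begin{theorem}\label{main}
Let $h$ satisfy {\rm(R)} and let $f\in C^4$. Let $\gamma\in C^2([0,S],\R^d)$ satisfy $\dot\gamma(s)\in\cA(\gamma(s))$ for all $s$. Then there are $c,\mu_0>0$ such that, for $0<\mu\le\mu_0$, the system {\rm(\ref{ham})} has a solution with $|p(t)|\le3$ and
\[
\Big|I(t)-\gamma\Big(\frac{\mu t}{|\ln\mu|}\Big)\Big|\le\mu^c\qquad\hbox{for }0\le t\le S\,\frac{|\ln\mu|}{\mu}.
\]
\end{theorem}

There is no hypothesis on $f_0$, which governs the motion at the resonances. The curve may cross multiple resonances or run inside a resonance. If only the image of the curve is prescribed, the following condition at $I$ suffices:
\begin{itemize}
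\item[(M)] for every $y\ne0$ there is a transverse point $x$ with $y\cdot\partial_\varphi\Gamma(I,x)>0$.
\end{itemize}

\begin{theorem}\label{paths}
Let $h$ satisfy {\rm(R)} and let $f\in C^4$.
\begin{itemize}
\item[(i)] If {\rm(M)} holds at each point of a compact $C^2$ curve, then for $\mu$ small the curve is followed within $\mu^c$ by an orbit, in time $O(\mu^{-1}|\ln\mu|)$.
\item[(ii)] {\rm(M)} holds at $I$ if $\Gamma(I,\cdot)$ has a non-degenerate local minimum or maximum.
\item[(iii)] On a compact set of actions {\rm(M)} is a $C^4$-open condition on $f$. There is $N=N(d)$ such that, for every $f\in C^\infty$ and almost every real trigonometric polynomial $\Pi(x)$ of order $N$, the perturbation $f+(1-\cos q)\Pi$ satisfies {\rm(M)} at every $I\in\R^d$.
\end{itemize}
\end{theorem}

By (i) and (ii), the Melnikov hypothesis of \cite{BBB} alone gives the optimal time in the whole action space. By (iii), one open and dense set of $C^r$ ($r\geq4$) or analytic perturbations serves for all curves in a given ball.

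Our next result bounds the speed of all orbits. For $h=|I|^2/2$ let $\mathcal C(I)\subset\R^{d+1}$ be the convex hull of the values of $\nabla_x\Gamma^+(I,\cdot)$ and $\nabla_x\Gamma^-(I,\cdot)$, and put
\[
\cB(I)=\{v\in\R^d:\ (v,-I\cdot v)\in\mathcal C(I)\}.
\]
Both sets are compact and convex. They contain $0$, since a gradient on the torus has zero mean.

\begin{theorem}\label{limit}
Let $h=|I|^2/2$, $f\in C^\infty$, $R,S>0$ and $\mu_n\to0$. For each $n$ take a solution with $\mu=\mu_n$ and an instant $t_n$. Suppose that $|p(t_n)|\le R$ and that $\gamma_n(s):=I(t_n+s|\ln\mu_n|/\mu_n)$ satisfies $|\gamma_n|\le R$ on $[0,S]$. Then a subsequence of $\gamma_n$ converges uniformly to a Lipschitz curve $\gamma$, and for almost every $s$
\begin{itemize}
\item[(i)] $|\dot\gamma(s)|\le\max\{|v|:v\in\cB(\gamma(s))\}$;
\item[(ii)] $\dot\gamma(s)\in\cB(\gamma(s))$, provided that $d=1$ or $\partial_\varphi f_0\equiv0$.
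\end{itemize}
\end{theorem}

In particular the stability theorem of \cite{BBB} holds for all smooth perturbations.

For Arnold's example the two bounds meet. Let $a_0,\dots,a_d>0$ and
\begin{equation}\label{arnold}
h=\frac{|I|^2}{2},\qquad f=(1-\cos q)\Big(a_0\cos t+\sum_{j=1}^da_j\cos\varphi_j\Big)+f_0(I,x),
\end{equation}
where $f_0$ is an arbitrary smooth function if $d=1$, and $f_0=0$ if $d\ge2$. Put
\[
A(\nu)=\frac{2\pi\nu}{\sinh(\pi\nu/2)},\qquad
\mathcal F(I,v)=\max\Big\{\frac{|I\cdot v|}{a_0A(1)},\frac{|v_1|}{a_1A(I_1)},\dots,\frac{|v_d|}{a_dA(I_d)}\Big\},
\]
and let $\dist_{\mathcal F}$ be the distance defined by the length $\int\mathcal F(\gamma,\dot\gamma)$. For non-empty bounded open sets $U_0,U_1\subset\R^d$, let $T_\mu$ be the infimum of the times in which an orbit, starting with $I\in U_0$ and $|p|\le3$, reaches $I\in U_1$.

\begin{theorem}\label{sharp}
For the system {\rm(\ref{arnold})},
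$\displaystyle\ \lim_{\mu\to0}\frac{\mu}{|\ln\mu|}\,T_\mu=\dist_{\mathcal F}(U_0,U_1)$.
\end{theorem}

For $d=1$, the least time needed to pass from $I<\omega_I$ to $I>\omega_F$, where $\omega_I<\omega_F$, is therefore
\[
\big(1+o(1)\big)\,\frac{|\ln\mu|}{2\pi\mu}\int_{\omega_I}^{\omega_F}\max\Big\{\frac{|\omega|\sinh(\pi/2)}{a_0},\ \frac{\sinh(\pi\omega/2)}{a_1\,\omega}\Big\}\,d\omega .
\]
This covers the perturbations of \cite{Arn} and \cite{DS}. We know of no earlier case in which the minimal time was determined beyond its order of magnitude.

\begin{remark}\rm
Some questions are left open. For general $f$ the closure of $\cA$ need not equal $\cB$, and we do not determine the exact constant. We do not claim that (M) is necessary. Our orbits are located within $\mu^c$ at all times, whereas \cite{BBB} locates the two non-resonant endpoints within $O(\mu)$. Finally, \cite{T3,DT} allow the unperturbed Hamiltonian to be a more general function of $I$ and of the pendulum energy.
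\end{remark}

Theorem \ref{main} is proved without any analysis of resonant zones. We cut time into windows of length slightly larger than $|\ln\mu|$. In each window we choose at random a homoclinic excursion, or none, so that the mean jump of $I$ is the prescribed one. The key estimate, Lemma \ref{density}, says that this process compresses the volume of the variables $(I,\varphi)$ by a bounded factor only, even after $1/\mu$ steps. Most orbits therefore spend a negligible time near resonances.

This last deduction is the idea of Anosov's averaging theorem \cite{An}. Lemma \ref{transition} is a version of Treschev's separatrix map \cite{T1}, and its main term is the scattering map of \cite{DLS2}. Random sequences of excursions were used in \cite{KZZ,CaG} to exhibit stochastic behaviour, and the preservation of volume was used in \cite{GT,GLS} to obtain recurrence. The proof of Theorem \ref{limit} follows \cite{BBB} in separating the orbits near the separatrices from the others. It adapts Nekhoroshev's trapping argument \cite{Ne} and Lochak's use of periodic approximations \cite{Lo}.

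Section 2 reduces the problem to a family of maps, and Section 3 chooses their probabilities. Section 4 studies the resulting process. Section 5 proves Theorems \ref{main} and \ref{paths}, and Section 6 proves Theorems \ref{limit} and \ref{sharp}.

\medskip\noindent{\bf Notations:}
We put $L=|\ln\mu|$ and always take $\mu$ small. The letter $C$ denotes constants independent of $\mu$. We write $\Ot(b)$ for a quantity bounded by $CL^Cb$, and $\Ot_1(b)$ if its first derivatives obey the same bound.

\section{The transition maps and the finite dimensional reduction}

In Sections 2--5 only bounded values of $I$ and $p$ matter. We cut off $f$ so that it has compact support, and we change $h$ outside a larger ball so that $\omega$ and its derivatives are bounded. Fix $\sigma\in(0,1/5]$, to be chosen in Lemma \ref{weights}, and let
\[
T\in2\pi\Z,\quad(1+\sigma)L\le T<(1+\sigma)L+2\pi,\qquad\delta=e^{-T/2},\qquad\e=\mu^{\sigma/2}.
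\]
For $z=(I,\phi)\in\cZ:=\R^d\times\T^d$ put
\[
\cL(z,\theta)=\Gamma(I,\phi+\omega\theta,\theta),\quad
\Phi(z)=\int_{-T/2}^{T/2}f_0(I,\phi+\omega t,t)\,dt,\quad
\cR(z)=(I,\phi+T\omega),
\]
and write $X_u=(-\partial_\phi u,\partial_Iu)$ for a function $u$ on $\cZ$. Note that $\Gamma\in C^3$.

A {\it branch} is a bounded $C^2$ function $\theta_a$ on an open set $U_a\subset\cZ$ such that $\theta_a(z)$ is a non-degenerate critical point of $\cL(z,\cdot)$. By the Implicit Function Theorem every transverse point lies on a branch. We set
\[
\Gamma_a=\cL(\cdot,\theta_a),\qquad\kappa_a=\partial_\phi\Gamma_a=\partial_\varphi\Gamma(I,\phi+\omega\theta_a,\theta_a),\qquad B_a=(-8e^{\theta_a},8e^{-\theta_a}).
\]
We use finitely many branches, bounded in modulus by some $W$, and put $R_0=8e^W+2$. The extra symbol $a=0$, with $\Gamma_0=0$ and $B_0=0$, means that no excursion is made. Let
\[
G_a=\cR\circ({\rm id}+\mu X_\Phi-\mu X_{\Gamma_a}).
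\]
At the instants $jT-T/2$, with $q$ reduced to $(-\pi,\pi]$, we use the coordinates
\[
\xi=(q-p)/\delta,\qquad z=(I,\varphi+\omega(I)T/2),\qquad\eta=(q+p)/\delta .
\]
By periodicity it is enough to describe the window $[-T/2,T/2]$.

\begin{lemma}\label{transition}
Let $|\xi|,|\eta'|\le R_0$. Let $z$ vary in a compact subset of $U_a$, or in all of $\cZ$ if $a=0$. Then there is a solution on $[-T/2,T/2]$, with $|p|\le3$, whose initial and final coordinates are $(\xi,z,\eta)$ and $(\xi',z',\eta')$, where, as functions of $(\xi,z,\eta')$,
\begin{equation}\label{cross}
z'=G_a(z)+\Ot_1(\mu^{1+\sigma}),\qquad(\xi',\eta)=B_a(z)+\Ot_1(\mu^\sigma).
\end{equation}
\end{lemma}

The proof is in the Appendix. For $a\ne0$ we multiply $\Gamma_a$, $B_a$ and the two remainders by a cut-off function $\chi_a(z)$ with compact support in $U_a$, and we keep the same names. Then (\ref{cross}) is defined for all $z\in\cZ$, and it describes true solutions wherever $\chi_a=1$. The two remainders have $C^1$ norms at most $\mu\e$ and $\e$. Since Hamiltonian vector fields are divergence free, and $X_\Phi=\Ot_1(1)$, $X_{\Gamma_a}=O(1)$, we have
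\begin{equation}\label{G}
\|DG_a^{\pm1}\|\le CL,\qquad\det DG_a=1+\Ot(\mu^2),\qquad G_a^{-1}=G_0^{-1}+O(\mu).
\end{equation}
The last estimate contains no power of $L$.

A {\it chain} with word $(a_1,\dots,a_n)$ is a sequence $(\xi_i,z_i,\eta_i)$, $0\le i\le n$, with $|\xi_i|,|\eta_i|\le R_0$, whose consecutive terms are related by (\ref{cross}) with $a=a_i$ at the $i$-th step.

\begin{lemma}\label{chains}
For every word of length $n=O(1/\mu)$ the following holds.
\begin{itemize}
\item[(i)] Given $k\in\{0,\dots,n\}$, there is exactly one chain with prescribed $\xi_0$, $z_k$, $\eta_n$.
\item[(ii)] If two chains have the same $(\xi_0,z_0)$, or the same $(z_n,\eta_n)$, then their points $z_i$ differ by $\Ot(\mu\e)$ for all $i$.
\item[(iii)] For $\xi_0=\eta_n=0$, the map $z_0\mapsto z_n$ is a diffeomorphism of $\cZ$ with Jacobian in $[1/2,2]$.
\end{itemize}
\end{lemma}

\begin{pf}
We lift $z$ to $\R^{2d}$ and put $\lambda=L^2$. For fixed $(\xi,\eta')$ the first relation in (\ref{cross}) is a diffeomorphism $z\mapsto z'$, which is $\lambda/2$-Lipschitz together with its inverse. Given $z_k$ and a sequence $\beta=(\xi_i,\eta_i)_{i=0}^n$, this relation determines all the $z_i$. The second relation then gives a new sequence $\beta'$, in which we keep $\xi_0$ and $\eta_n$. Chains are the fixed points of $\beta\mapsto\beta'$.

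Let $\|\beta\|=\max_i\lambda^{-|i-k|}(|\xi_i|+|\eta_i|)$, and let $\Delta$ denote the difference between two sets of data. Induction on $|i-k|$ gives
\begin{equation}\label{dz}
|\Delta z_i|\le\lambda^{|i-k|}\big(|\Delta z_k|+C\lambda\mu\e\|\Delta\beta\|\big).
\end{equation}
Neighbouring weights differ by a factor $\lambda$, and $\lambda^2\e\to0$. So the second relation gives
\begin{equation}\label{db}
\|\Delta\beta'\|\le C\lambda|\Delta z_k|+\tfrac12\|\Delta\beta\|+\lambda^{-k}|\Delta\xi_0|+\lambda^{k-n}|\Delta\eta_n| .
\end{equation}
For fixed $\xi_0,z_k,\eta_n$ we thus have a contraction. This proves (i), with $C^1$ dependence on $z_k$.

For (ii) take $k=0$. Then (\ref{db}) gives $\|\Delta\beta\|\le C\lambda^{-n}$, and (\ref{dz}) gives $|\Delta z_i|\le C\lambda\mu\e$. The other case is the same with $k=n$.

For (iii), by (i) each $z_k$ parametrizes the chains with $\xi_0=\eta_n=0$. By (\ref{db}), $\xi_k$ and $\eta_{k+1}$ are $C\lambda^2$-Lipschitz functions of $z_k$. Hence $\partial z_{k+1}/\partial z_k=DG_{a_{k+1}}+\Ot(\mu\e)$, and by (\ref{G}) its determinant is $1+\Ot(\mu\e)$. The product of the $n$ determinants is $1+\Ot(\e)$.
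\end{pf}

\section{Admissible velocities}

The integrand defining $\ell$ is the supremum of $0$ and of the functions ${\bf 1}_{U_a}\,y\cdot\kappa_a$ over a countable family of branches. It is non-negative and lower semicontinuous in $(I,\phi,y)$. Three facts follow.
\begin{itemize}
\item By Fatou's lemma $\ell$ is lower semicontinuous. So the set $\{(I,v):v\in\cA(I)\}$ is open.
\item $\ell(I,y)>0$ if and only if $y\cdot\partial_\varphi\Gamma>0$ at some transverse point. So (M) is equivalent to $0\in\cA(I)$.
\item If $\Omega(I)$ is non-resonant, each line $(\phi,0)+\R\Omega$ is dense, hence contains transverse points arbitrarily close to any given one. This gives the description of $\cA(I)$ stated in the Introduction.
\end{itemize}

\begin{lemma}\label{weights}
Let $\gamma$ be as in Theorem \ref{main}. There are $\sigma\in(0,1/5]$, $r_0>0$, finitely many branches $\theta_a$ and compact sets $K_a\subset U_a$ with the following property. For each $\vartheta\in[1,1+2\sigma]$ there are functions $\rho_a(s,z)\ge0$ on $[0,S]\times\cZ$, Lipschitz uniformly in $\vartheta$ and vanishing for $z\notin K_a$, such that $\sum_a\rho_a\le1$ and
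\begin{equation}\label{mean}
V(s,I):=\sum_a\langle\rho_a\kappa_a\rangle=\vartheta\dot\gamma(s)\qquad\hbox{whenever }|I-\gamma(s)|\le r_0 .
\end{equation}
\end{lemma}

\begin{pf}
A {\it rule} at $I_0$ is a finite family of branches and of smooth functions $\rho_a(\phi)\ge0$, with $\sum\rho_a\le1$ and $\{I_0\}\times{\rm supp}\,\rho_a\subset U_a$. Its mean $\sum\langle\rho_a\kappa_a\rangle$ is a $C^1$ function of $I$ near $I_0$. Rules can be mixed, so the set $\mathcal M$ of their means at $I_0$ is convex.

We claim that $\sup_{v\in\mathcal M}y\cdot v\ge\ell(I_0,y)$ for every $y$. By monotone convergence, finitely many branches give $\ell(I_0,y)$ up to an arbitrarily small error. Split the set of $\phi$ where the maximum of $y\cdot\kappa_a$ over these branches is positive into disjoint Borel sets, according to the branch which attains it. Replace these sets by compact subsets of nearly full measure, and take bump functions with disjoint supports around them. This proves the claim. By separation of convex sets, $\cA(I_0)$ is contained in the interior of $\mathcal M$.

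Hence for each $s_0$ there are $d+1$ rules at $\gamma(s_0)$ whose means span a simplex with $\dot\gamma(s_0)$ in its interior. For $(s,I,\vartheta)$ near $(s_0,\gamma(s_0),1)$, the barycentric coordinates of $\vartheta\dot\gamma(s)$ with respect to the means at $I$ are positive and $C^1$. Mixing the rules with these coefficients gives (\ref{mean}) locally. We conclude with a finite partition of unity in $s$ and a cut-off function of $I-\gamma(s)$.
\end{pf}

From now on $\vartheta=T/L$, $\rho_0=1-\sum_{a\ne0}\rho_a$, and $\chi_a=1$ in a neighbourhood of $K_a$.

\section{The random pseudo-diffusion orbit}

Let $n=\lceil S/(\mu\vartheta)\rceil+1$ and $s_j=\min\{j\mu\vartheta,S\}$, and fix $r\in(0,1)$. Choose $z_0=\hat z_0$ uniformly in $\{|I-\gamma(0)|\le r\}\times\T^d$. Once $a_1,\dots,a_j$ are chosen, let $\hat z_j=(\hat I_j,\hat\phi_j)$ be the last point $z_j$ of the chain with this word, with initial point $z_0$ and with $\xi_0=\eta_j=0$. Then choose $a_{j+1}=a$ with probability $\rho_a(s_j,\hat z_j)$.

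An initial segment of a chain is a chain. So, by Lemma \ref{chains}(ii), each longer chain with the same $\xi_0$, $z_0$ and first $j$ symbols satisfies $z_j=\hat z_j+\Ot(\mu\e)$. In particular
\begin{equation}\label{pseudo}
\hat z_{j+1}=G_{a_{j+1}}(\hat z_j)+\Ot(\mu\e).
\end{equation}
Arbitrary errors of this size could concentrate the process on a resonance. The next lemma shows that the actual errors do not.

\begin{lemma}\label{density}
For every $j\le n$ the law of $\hat z_j$ has a density bounded by $Cr^{-d}$.
\end{lemma}

\begin{pf}
Fix $z\in\cZ$. For each word $(a_1,\dots,a_j)$ take the chain with $\xi_0=\eta_j=0$ and $z_j=z$. Let $\hat z_i$ be the points defined by its initial point $z_0$ and by this word. By Lemma \ref{chains}(iii), the density at $z$ is at most
\begin{equation}\label{sum}
Cr^{-d}\sum_{a_1,\dots,a_j}\ \prod_{i=1}^j\rho_{a_i}(s_{i-1},\hat z_{i-1}).
\end{equation}
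Put $\check z_j=z$. For $i<j$ let $\check z_i$ be the initial point of the chain with word $(a_{i+1},\dots,a_j)$ which starts with $\xi=0$ and ends at $z$ with $\eta=0$. It does not depend on $a_1,\dots,a_i$. Both cases of Lemma \ref{chains}(ii) apply, and give $\hat z_{i-1}=z_{i-1}+\Ot(\mu\e)$ and $z_i=\check z_i+\Ot(\mu\e)$. By (\ref{cross}) and (\ref{G}),
\[
\hat z_{i-1}=G_{a_i}^{-1}(\check z_i)+\Ot(\mu\e)=G_0^{-1}(\check z_i)+O(\mu).
\]
So the $i$-th factor in (\ref{sum}) is at most $\rho_{a_i}(s_{i-1},G_0^{-1}(\check z_i))+C\mu$. This bound does not depend on $a_1,\dots,a_{i-1}$, and its sum over $a_i$ is at most $1+C\mu$. Summing over $a_1$, then over $a_2$, and so on, we bound the sum in (\ref{sum}) by $(1+C\mu)^j\le C$.
\end{pf}

\begin{lemma}\label{average}
There is $c_1>0$, independent of $r$, such that
\[
\mathbb E\,\max_{j\le n}\Big|\hat I_j-\hat I_0-\mu\sum_{i<j}V(s_i,\hat I_i)\Big|=\Ot(r^{-d}\mu^{c_1}).
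\]
\end{lemma}

\begin{pf}
Put $D(s,z)=\sum_a\rho_a\kappa_a-\partial_\phi\Phi-V$. This function has zero mean in $\phi$ and compact support in $I$. Its size and its Lipschitz constant are $\Ot(1)$. By (\ref{pseudo}),
\[
\hat I_{i+1}-\hat I_i=\mu V(s_i,\hat I_i)+\mu D(s_i,\hat z_i)+\mu Y_i+\Ot(\mu\e),
\]
where $Y_i=\kappa_{a_{i+1}}(\hat z_i)-\sum_a\rho_a(s_i,\hat z_i)\kappa_a(\hat z_i)$ are bounded martingale differences. By Doob's inequality they contribute $O(\mu^{1/2})$. The last terms contribute $\Ot(\e)$.

To estimate the terms $D$, we group the indices in blocks of length $m=\lfloor\mu^{-1/3}\rfloor$. By (\ref{pseudo}), $\hat z_{j+i}=\cR^i\hat z_j+\Ot(m^2\mu)$ for $i\le m$. Hence
\[
\frac1m\sum_{i<m}D(s_{j+i},\hat z_{j+i})=D^m(s_j,\hat z_j)+\Ot(\mu^{1/3}),\qquad D^m(s,z):=\frac1m\sum_{i<m}D(s,\cR^iz).
\]
An incomplete block contributes $\Ot(m\mu)$. There are $O(1/(m\mu))$ blocks. By Lemma \ref{density} it is therefore enough to bound $\|D^m(s,\cdot)\|_{L^2(\cZ)}$ by a positive power of $\mu$.

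Let $D_k(s,I)$ be the Fourier coefficients of $D$ in $\phi$. Then
\[
\langle|D^m|^2\rangle=\sum_{k\neq0}|D_k|^2\Big|\frac1m\sum_{j<m}e^{{\rm i}jTk\cdot\omega(I)}\Big|^2 .
\]
Put $\lambda=m^{-1/2}$ and $K=\lambda^{-\alpha/(d+3)}$. Since $D$ is Lipschitz, the modes $|k|>K$ contribute $\Ot(K^{-2})$. If $\dist(Tk\cdot\omega(I),2\pi\Z)\ge\lambda$ for all $0<|k|\le K$, the other modes contribute $\Ot((m\lambda)^{-2})=\Ot(m^{-1})$. For each $k$ only $O(TK)$ multiples of $2\pi$ are relevant. So by (R) the remaining values of $I$ have measure $\Ot(K^{d+1}\lambda^\alpha)=\Ot(K^{-2})$. Thus $\|D^m\|_{L^2}^2=\Ot(K^{-2}+m^{-1})$.
\end{pf}

\section{The diffusion orbit}

\begin{pf}[ of Theorem \ref{main}]
Take $r=\mu^{c_1/(d+2)}$. The expectation in Lemma \ref{average} is then $\Ot(r^2)$. So with probability tending to one the maximum in that lemma is at most $r$. Fix such an outcome.

We claim that $|\hat I_j-\gamma(s_j)|\le2r+O(\mu)<r_0$ for all $j\le n$. If this holds for the indices $i<j$, then (\ref{mean}) gives
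\[
\mu\sum_{i<j}V(s_i,\hat I_i)=\mu\vartheta\sum_{i<j}\dot\gamma(s_i)=\gamma(s_j)-\gamma(0)+O(\mu),
\]
and the claim follows for $j$.

Consider the chain with the whole word, with initial point $z_0$ and with $\xi_0=\eta_n=0$. It satisfies $z_j=\hat z_j+\Ot(\mu\e)$. If $a_{j+1}\neq0$, then almost surely $\hat z_j\in K_{a_{j+1}}$, so $\chi_{a_{j+1}}(z_j)=1$. Every step of the chain is therefore a solution given by Lemma \ref{transition}. These solutions have the same coordinates at the junctions, so they form one solution on $[-T/2,nT-T/2]\supset[0,SL/\mu]$. In each window $I$ varies by $O(\mu L)$. Hence $|I(t)-\gamma(\mu t/L)|\le3r$ for $0\le t\le SL/\mu$.
\end{pf}

\begin{pf}[ of Theorem \ref{paths}]
(i) By Section 3 and compactness, the sets $\cA(I)$ along the curve contain a fixed ball centred at $0$. We apply Theorem \ref{main} to a slow parametrization of the curve.

(ii) Near the extremum $\partial_\Omega^2\Gamma\ne0$, and $\nabla_x\Gamma$ is a local diffeomorphism. So it takes the value $(v,-\omega\cdot v)$, at a transverse point, for every small $v$.

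(iii) A transverse point with $y\cdot\partial_\varphi\Gamma>0$ persists under small changes of $I$ and $y$ and under $C^2$-small changes of $\Gamma$. Openness follows by compactness.

Call $x$ {\it exceptional} for $I$ in either of two cases: it is a degenerate critical point of $\Gamma(I,\cdot)$, or it is a zero of $\Psi=(\partial_\Omega\Gamma,\partial_\Omega^2\Gamma)$ at which $D_x\Psi$ has rank less than $2$. In linear coordinates whose first axis is $\Omega$, each case is an algebraic condition of codimension at least $d+2$ on the $3$-jet of $\Gamma$. In the second case, the equation $\Psi=0$ gives $2$ conditions and the rank gives $d$ more.

Adding $(1-\cos q)\Pi$ to $f$ adds $-\sum_kA(k\cdot\Omega)\Pi_ke^{{\rm i}k\cdot x}$ to $\Gamma$, and $A>0$. For $N$ large, trigonometric polynomials of order $N$ have arbitrary $3$-jets at any $d+1$ distinct points. So the tuples $(I,x_1,\dots,x_{d+1},\Pi)$ with distinct exceptional points $x_i$ lie in a countable union of submanifolds of codimension at least $(d+1)(d+2)$. This exceeds the number $d+(d+1)^2$ of the variables $I,x_i$. Hence, for almost every $\Pi$, each $I$ has at most $d$ exceptional points.

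Fix such a $\Pi$ and any $I$. Some global minimum of $\Gamma(I,\cdot)$ is isolated, since either one of them is non-degenerate or they are finitely many. Minimizing $\Gamma-(v,-\omega\cdot v)\cdot x$ near it, we find for each small $v$ a point with $\partial_\Omega\Gamma=0$ and $\partial_\varphi\Gamma=v$. Apart from finitely many points, $\{\Psi=0\}$ is a manifold of dimension $d-1$, so its image under $\partial_\varphi\Gamma$ has measure zero. Thus almost every small $v$ comes from a transverse point, and (M) holds.
\end{pf}

\section{The speed limit and the sharp time}

In this section $h=|I|^2/2$ and $f\in C^\infty$. We first show that drift is possible only in a layer of width $\mu^{1-\sigma}$ around the separatrices, for any $\sigma>0$.

\begin{lemma}\label{outer}
For all $\sigma\in(0,1)$ and $R>0$ there is $c>0$ with the following property. If $|I|,|p|\le R$ and $|P|\ge\mu^{1-\sigma}$ at some instant $t_0$, then $|I(t)-I(t_0)|\le\mu^c$ for $|t-t_0|\le\mu^{-2}$.
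\end{lemma}

\begin{pf}
The two directions of time are alike, so we treat $t\geq t_0$. Put $\varkappa=|P(w(t_0))|$, and let $\mathcal U$ be the component of $\{\varkappa/2<|P|<2\varkappa\}$ containing $w(t_0)$. We follow the solution while $t\le t_0+\mu^{-2}$, $w\in\mathcal U$ and $|I|<R+1$.

{\it Step 1: the pendulum.} Let $J$ be the action of the pendulum in $\mathcal U$ and $\nu(J)=dP/dJ$ its frequency. We need two facts.
\begin{itemize}
\item[(a)] All derivatives of $w$ and $\nu$ with respect to $J/\varkappa$ and to the angle are $\Ot(1)$. If $P(w(t_0))<-1/2$ we use instead analytic canonical coordinates $(u_1,u_2)$ with $J=(u_1^2+u_2^2)/2$, which are regular at the elliptic point.
\item[(b)] There is $n_0\geq2$ such that, for every $b\in\R$, the oscillation of $\nu(J)+bJ$ on an interval of length $\varkappa l$, $l\le1$, is at least $l^{n_0}L^{-5}$.
\end{itemize}
Near the saddle there are analytic canonical coordinates in which $P$ is a function of their product \cite{Mo}. The flow multiplies them by $e^{\mp\lambda(P)t}$, with $\lambda$ analytic and $\lambda(0)=1$. So for small $\varkappa$ the time between two passages through $q=\pi$ is $-\lambda(P)^{-1}\ln|P|$ plus an analytic function. Moreover, along one period, the derivatives $(P\partial_P)^k\partial_t^lw$ are bounded by powers of $|\ln\varkappa|$. This gives (a). It also shows that $|\nu''|=|\nu\,\partial_P^2(\nu^2/2)|$ is of order $\varkappa^{-2}|\ln\varkappa|^{-4}$, which gives (b). For $\varkappa$ bounded below, (a) follows by compactness. In that range (b) holds because $\nu$ is analytic and not affine, so that $\nu''$ has finitely many zeros, of finite order.

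{\it Step 2: approximate integrals.} Add the action $E$ conjugate to $t$, and divide the Hamiltonian and the actions $(I,E,J)$ by $\varkappa$. We obtain $H_0(\hat y)+\epsilon f$, where $\hat y=(I,E,J)/\varkappa$, $\epsilon=\mu/\varkappa\le\mu^\sigma$ and $\nabla H_0=\varpi:=(I,1,\nu)$. The functions $\hat y$ generate an action of $\T^{d+2}$. We denote its generators by $\partial_\theta$, and Fourier expansions refer to it.

Let $K=\mu^{-c_0}$ with $c_0>0$, let $\mu^{\sigma/6}\le\beta\le1$, and let $\Lambda$ be a subspace of $\R^{d+2}$. Let $\mathcal D$ be the region where $|k\cdot\varpi|>\beta/2$ for all $k\in\Z^{d+2}\setminus\Lambda$ with $|k|\le K$. We claim that, on a time interval which the solution spends in $\mathcal D$, the increment of $\hat y$ satisfies
\begin{equation}\label{plane}
\dist(\Delta\hat y,\Lambda)\le\mu^{\sigma/2}.
\end{equation}

Let $\mathcal S_m$ be the class of functions $u$ on $\mathcal D$, independent of $E$, with $\partial^l\partial_\theta^Mu=\Ot(\beta^{-m-l})$ for all $l,M$. Here $\partial$ is any derivative in the rescaled coordinates. By (a), $f\in\mathcal S_0$. Clearly $\{\mathcal S_m,\mathcal S_{m'}\}\subset\mathcal S_{m+m'+2}$. The Fourier coefficients of $u\in\mathcal S_m$ decay faster than any power of $|k|$. So dividing the harmonics $k\notin\Lambda$, $|k|\le K$, by ${\rm i}k\cdot\varpi$ and discarding the others maps $\mathcal S_m$ to $\mathcal S_{m+1}$. For the same reason the harmonics $|k|>K$ add up to $O(\mu^\infty)$, with all derivatives.

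Solving the homological equations order by order, we get a formal series $\chi=\sum_{j\ge1}\epsilon^j\chi_j$ such that
\[
e^{{\rm ad}\chi}(H_0+\epsilon f)=H_0+\sum_{j\ge1}\epsilon^jg_j,
\]
where $g_j$ contains only harmonics with $k\in\Lambda$ or $|k|>K$. By induction $\chi_j\in\mathcal S_{3j-2}$, while $g_j$ and $\{\chi_j,H_0\}$ belong to $\mathcal S_{3j-3}$. For a unit vector $v\perp\Lambda$ write $e^{-{\rm ad}\chi}(v\cdot\hat y)=v\cdot\hat y+\sum\epsilon^jY_j$, so that $Y_j\in\mathcal S_{3j-2}$. Let $Y$ be the truncation of this series at order $N>6/\sigma$. Since $\{v\cdot\hat y,g_j\}=O(\mu^\infty)$,
\[
\dot Y=\epsilon^{N+1}\{Y_N,f\}+O(\mu^\infty)=O(\mu^3),\qquad Y-v\cdot\hat y=\Ot(\epsilon/\beta).
\]
This proves (\ref{plane}).

{\it Step 3: trapping.} Put $\zeta=(I,J/\varkappa)$, $\beta_0=\mu^{\sigma/6}$, $\beta_m=\beta_{m-1}^{1/(2n_0)}$ and $r_m=\beta_m/K^2$, for $m\le d+2$. Let $\Lambda(t,\beta)$ be the span of the integer vectors $k$ with $|k|\le K$ and $|k\cdot\varpi(t)|\le\beta$. For $c_0$ small we prove by induction on $m$:
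\begin{center}
if $\dim\Lambda(t_1,\beta_m)\le m$, then $|\zeta(t)-\zeta(t_1)|\le r_m$ for $t\ge t_1$.
\end{center}
Put $\Lambda=\Lambda(t_1,\beta_m)$. As long as $|\zeta-\zeta(t_1)|\le r_m$, the solution lies in the region $\mathcal D$ defined by $\Lambda$ and $\beta_m$, and $\Lambda(t,\beta_{m-1})\subset\Lambda$ if $m\geq1$. The case $m=0$ follows from (\ref{plane}).

Let $m\ge1$, and let $t_2$ be the first instant with $|\zeta(t_2)-\zeta(t_1)|=r_m/2$. If there is none, we are done. If $\dim\Lambda(t,\beta_{m-1})\le m-1$ for some $t\in[t_1,t_2]$, the inductive hypothesis applies from $t$ on, and we conclude because $r_{m-1}<r_m/2$.

Otherwise $\Lambda(t,\beta_{m-1})=\Lambda$ on $[t_1,t_2]$. The Gram determinant of independent integer vectors is at least $1$. So by Cramer's rule the orthogonal projection of $\varpi(t)$ on $\Lambda$ is at most $K^C\beta_{m-1}$. Let $\Lambda'$ be the image of $\Lambda$ obtained by dropping the component $E$, and let $\Delta$ denote increments from $t_1$. The space $\Lambda'$ is again spanned by integer vectors of norm at most $K$. The same rule and (\ref{plane}) give, on $[t_1,t_2]$,
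\begin{equation}\label{two}
|{\rm proj}_{\Lambda'}(\Delta I,\Delta\nu)|\le K^C\beta_{m-1},\qquad\dist\big((\Delta I,\Delta J),\Lambda'\big)\le\varkappa\mu^{\sigma/2}.
\end{equation}
If the last component vanishes on $\Lambda'$, this gives $|\Delta\zeta|\le K^C\beta_{m-1}$. If not, write $\Lambda'=\Lambda''\oplus\R(b,1)$, where the last component vanishes on $\Lambda''$, $b\perp\Lambda''$ and $|b|\le K$. Then (\ref{two}) gives first $\Delta I=b\,\Delta J+O(K^C\beta_{m-1})$ and then
\[
\Delta\nu+|b|^2\Delta J=O(K^C\beta_{m-1}).
\]
By (b), $|\Delta J|/\varkappa\le K^C\beta_{m-1}^{1/n_0}$. In both cases $|\Delta\zeta|\le K^C\beta_m^2$. For $c_0$ small this is less than $r_m/2$, a contradiction.

For $m=d+2$ the hypothesis always holds. So $|\zeta(t)-\zeta(t_0)|\le\beta_{d+2}$, which is a positive power of $\mu$. In particular the solution does not leave $\{w\in\mathcal U,\ |I|<R+1\}$.
\end{pf}

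We turn to the orbits in the layer. Put $g=f-f_0$. The {\it slow time} is $s=\mu t/L$. For a time interval $\cJ$ of slow length $\tau$ let
\[
k(\cJ)=-\frac\mu\tau\int_\cJ\partial_\varphi g\,dt .
\]
In the next two lemmas we assume that $\sigma\le1/10$, and that $I$ is bounded and $|P|\le\mu^{1-\sigma}$ on the intervals considered, enlarged by a time $L$ on both sides.

\begin{lemma}\label{layer}
If $\tau\ge\mu^{1/2}$ then $k(\cJ)=O(1)$. For all $I_*$ and $\epsilon>0$ there is $\eta>0$ such that, if moreover $\sigma\le\eta$ and $|I-I_*|\le\eta$ on $\cJ$, then $\dist(k(\cJ),\cB(I_*))\le\epsilon$ for $\mu$ small.
\end{lemma}

\begin{pf}
The vector field $\mathcal N(w)=(p,\sin q)$ of the pendulum is $1$-Lipschitz. Let $\theta_j$ be the successive instants with $q=\pi$ (mod $2\pi$), and let $I_j,x_j$ be the values of $I,x$ at $\theta_j$. For a sign depending on $j$, Gronwall's lemma gives
\[
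|w(\theta_j+t)-w^\pm(t)|\le C\mu^{1-\sigma}e^{|t|}.
\]
Hence $\theta_{j+1}-\theta_j\ge(1-2\sigma)L$.

Outside the intervals $|t-\theta_j|\le L/4$ we have $|w|\le\mu^{1/5}$. Indeed, otherwise $w$ is $O(\mu^{4/5-\sigma})$-close to a point $w^\pm(t')$ with $|t'|\le L/5+C$. By Gronwall's lemma it then crosses $q=\pi$ within a time $L/5+C$.

It follows that, for a smooth function $u(I,x,w)$ vanishing at $w=0$,
\[
\frac\mu\tau\int_\cJ u\,dt=\frac\mu\tau\sum_{\theta_j\in\cJ}\int_\R u\big(I_j,x_j+\Omega(I_j)t,w^\pm(t)\big)\,dt+O\Big(\frac\mu\tau+\mu^{1/5}L\Big).
\]
Put $M=\frac\mu\tau\sum_{\theta_j\in\cJ}\nabla_x\Gamma^\pm(I_j,x_j)$. Taking $u=\partial_\varphi g$, we see that $k(\cJ)$ is the $\varphi$-component of $M$ up to $o(1)$. The sum has at most $\tau/((1-2\sigma)\mu)+1$ terms, and $0\in\mathcal C(I_*)$. So $M=O(1)$, and under the additional hypotheses $\dist(M,\mathcal C(I_*))\le C\eta+o(1)$.

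Next we use $\dot P=-\mu\,\partial_wf\cdot\mathcal N$. Integration by parts gives $\int_\R\partial_wf\cdot\dot w^\pm\,dt=\partial_\Omega\Gamma^\pm$. The increment of $P$ on $\cJ$ is at most $2\mu^{1-\sigma}=o(\tau)$. Taking $u=\partial_wf\cdot\mathcal N$ we obtain $|\Omega(I_*)\cdot M|\le C\eta+o(1)$. The conclusion follows from the compactness of $\mathcal C(I_*)$.
\end{pf}

The force $\partial_\varphi f_0$ acts all the time, and so could a priori be $L$ times more effective than the excursions. Convexity prevents this.

\begin{lemma}\label{inner}
Let $V\geq0$, and let $\Delta I$ be the increment of $I$ on an interval of slow length $\tau\le S$. If $|k(\cJ)|\le V$ for all subintervals $\cJ$ of slow length $\mu^{1/2}$, then $|\Delta I|\le V\tau+o(1)$. If $d=1$ and $\pm k(\cJ)\le V$ for these subintervals, then $\pm\Delta I\le V\tau+o(1)$.
\end{lemma}

\begin{pf}
We use the slow time, in which $|dI/ds|\le CL$. Take any instant as $s=0$. By Dirichlet's theorem there are an integer $1\le Q\le\mu^{-1/8}$ and $I^*\in Q^{-1}\Z^d$ with $|I(0)-I^*|\le CQ^{-1}\mu^{1/(8d)}$. Put
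\[
r=LQ^{-1}\mu^{1/(8d)}\ge\mu^{1/4},\qquad D=I-I^*.
\]
Then $D(0)=o(r)$ and $|D|\le CLr$ on $[0,r]$. It suffices to prove the estimates on $[0,r]$ with a uniform error $o(r)$. Indeed such intervals can be laid end to end, and a last incomplete one contributes $O(Lr)=o(1)$.

The linear flow of $\Omega^*=(I^*,1)$ has period $2\pi Q$. Let $\bar f$ be the average of $f_0$ along it, and let
\[
\psi(I,x)=\frac1{2\pi Q}\int_0^{2\pi Q}t\,(f_0-\bar f)(I,x+\Omega^*t)\,dt .
\]
Then $\Omega^*\cdot\nabla_x\bar f=0$, $\Omega^*\cdot\nabla_x\psi=f_0-\bar f$ and $\|\psi\|_{C^2}\le CQ$. Since $\dot x=\Omega^*+(D,0)+O(\mu)$ and $\dot I=O(\mu)$, we have along the solution
\[
D\cdot\partial_\varphi f_0=\frac d{dt}\big(\bar f+D\cdot\partial_\varphi\psi\big)+O(Q\mu+Q|D|^2).
\]
Now $\frac d{dt}\frac12|D|^2=-\mu D\cdot\partial_\varphi(f_0+g)$. On any part of $[0,r]$ the term $f_0$ contributes $O(\mu+L^3Qr^3)=o(r^2)$.

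Divide the slow time into consecutive intervals $\cJ$ of length $\mu^{1/2}$, and let $k(s)=k(\cJ)$ on each of them. On $\cJ$ the vector $D$ varies by $O(L\mu^{1/2})$. So, for $0\le s_1\le s_2\le r$,
\[
\tfrac12|D(s_2)|^2-\tfrac12|D(s_1)|^2=\int_{s_1}^{s_2}D\cdot k\,ds+O(L^2r\mu^{1/2})+o(r^2),
\]
and both errors are $o(r^2)$. With $s_1=0$ we get $\frac12|D(s)|^2\le o(r^2)+V\int_0^s|D|$. Integrating this inequality gives $|D(r)|\le Vr+o(r)$.

If $d=1$ and $\pm D(r)>0$, we start instead from the last zero $s_1$ of $D$, or from $s_1=0$ if there is none. On $[s_1,r]$ we have $Dk\le V|D|$, and the same argument applies.
\end{pf}

\begin{pf}[ of Theorem \ref{limit}]
Fix $\sigma\le1/10$. Suppose that $|P|\geq\mu^{1-\sigma}$ somewhere on the enlarged time interval. At the closest such instant to $t_n$ the variable $p$ is bounded, so by Lemma \ref{outer} $\gamma_n$ is constant up to $o(1)$. Otherwise Lemmas \ref{layer} and \ref{inner} apply. In both cases $|\gamma_n(s)-\gamma_n(s')|\le C|s-s'|+o(1)$. So a subsequence converges uniformly to a Lipschitz curve $\gamma$.

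If $\gamma$ is constant there is nothing to prove. If it is not, then for every $\sigma$ the solutions of the subsequence lie in the layer for $n$ large. Let $s$ be a point where $\gamma$ is differentiable, and let $I_*=\gamma(s)$ and $\epsilon>0$. By Lemma \ref{layer}, for $n$ large all the vectors $k(\cJ)$ near $s$ are $\epsilon$-close to $\cB(I_*)$. Lemma \ref{inner} then gives (i), and (ii) for $d=1$, up to an error $\epsilon$, which is arbitrary. If $\partial_\varphi f_0\equiv0$, the increment of $I$ on $\cJ$ is exactly $\tau k(\cJ)$, and (ii) follows directly.
\end{pf}

\begin{pf}[ of Theorem \ref{sharp}]
We have $1-\cos q=2/\cosh^2s$ along $w^\pm$, so
\[
\Gamma^\pm=-a_0A(1)\cos t-\sum_ja_jA(I_j)\cos\varphi_j .
\]
The values of $\nabla_x\Gamma^\pm$ fill a box. Hence $\cB(I)=\{v:\mathcal F(I,v)\le1\}$.

{\it Lower bound.} Suppose that $T_{\mu_n}<S|\ln\mu_n|/\mu_n$ for a sequence $\mu_n\to0$. Multiply $f$ by a cut-off function of $I$ which equals $1$ on a large ball. This keeps $I$ bounded and can only shrink $\cB$. The sets $\cB(I)$ are uniformly bounded, so by Theorem \ref{limit} the orbits do not reach the cut-off region for $n$ large. By Theorem \ref{limit}(ii), a limit curve joins $\overline U_0$ to $\overline U_1$ in time at most $S$, with $\mathcal F(\gamma,\dot\gamma)\le1$. Thus $S\ge\dist_{\mathcal F}(U_0,U_1)$.

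{\it Upper bound.} By Theorem \ref{paths}(ii), $0\in\cA(I)$ for every $I$. So the function $\mathcal F_\cA(I,v)=\inf\{m>0:v/m\in\cA(I)\}$ is finite, and by Section 3 it is upper semicontinuous. If $\mathcal F(I,v)<1$, then $\nabla_x\Gamma=(v,-I\cdot v)$ at a point where all the cosines are positive, and this point is transverse. Hence $\mathcal F_\cA\le\mathcal F$ whenever $\Omega(I)$ is non-resonant.

Take a smooth curve $\gamma$ from $U_0$ to $U_1$ of length less than $\dist_{\mathcal F}(U_0,U_1)+\epsilon$. By Fubini's theorem, after a small translation $\Omega(\gamma(s))$ is non-resonant for almost every $s$. By upper semicontinuity there is a smooth function $m(s)>\mathcal F_\cA(\gamma(s),\dot\gamma(s))$ with $\int m<\dist_{\mathcal F}(U_0,U_1)+2\epsilon$. Parametrized by $\int m\,ds$, the curve satisfies the hypothesis of Theorem \ref{main}. Therefore $\limsup\mu T_\mu/L\le\dist_{\mathcal F}(U_0,U_1)+2\epsilon$.
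\end{pf}

\section{Appendix}

\begin{pf}[ of Lemma \ref{transition}]
Put $\zeta=(I,\phi)$ with $\phi=\varphi-\omega(I)t$, and $F(\zeta,w,t)=f(I,\phi+\omega(I)t,t,w)$. The equations of motion become
\[
\dot\zeta=\mu X_F,\qquad\dot w=\mathcal N(w)+\mu Y,\qquad\mathcal N=(p,\sin q),\quad Y=(\partial_pF,-\partial_qF).
\]
Here $\|D\mathcal N\|\le1$, $Y$ is bounded, and the derivatives of $F$ up to order four are $\Ot(1)$ for $|t|\le T$. Moreover $z=\zeta(-T/2)$ and $z'=\cR(\zeta(T/2))$. Recall that $\delta^2$ is of order $\mu^{1+\sigma}$.

Let $a\neq0$. We shoot from the instant $\theta$, with $\zeta=\zeta_0$ and $w=(\pi,2+\mu u/2)$, where $\theta$ and $u$ are bounded. For $|s|\le T/2+|\theta|$ write
\[
w(\theta+s)=w^+(s)+\mu v(s),\qquad\zeta(\theta+s)=\zeta_0+\mu y(s).
\]
For the moment $\Ot_1$ refers to the variables $(\zeta_0,\theta,u,s)$.

Gronwall's lemma gives $v=O(e^{|s|})$ and $y=\Ot(1)$. A derivative $\partial$ with respect to $(\zeta_0,\theta,u)$ satisfies
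\[
|\partial\dot v|\le|\partial v|+\Ot(1+\mu|\partial v|+\mu|\partial y|),\qquad|\partial\dot y|=\Ot(1+\mu|\partial v|+\mu|\partial y|).
\]
Since $\mu e^{|s|}=O(\mu/\delta)$ is small, $v=\Ot_1(e^{|s|})$ and $y=\Ot_1(1)$. Inserting these bounds in the equations, we get
\begin{equation}\label{first}
v=v_1+\Ot_1(\mu e^{2|s|}),\qquad y=\int_0^sX_F(\zeta_0,w^+(s'),\theta+s')\,ds'+\Ot_1(\mu e^{|s|}),
\end{equation}
where $\dot v_1=D\mathcal N(w^+)v_1+Y(\zeta_0,w^+,\theta+s)$ and $v_1(0)=(0,u/2)$.

The linearized pendulum preserves $dP(w^+)v_1$. Therefore
\[
dP(w^+(s))\,v_1(s)=u-\int_0^s\partial_wF\cdot\dot w^+\,ds'.
\]
Let $M^\pm(\zeta_0,\theta)$ be the limits of this integral as $s\to\pm\infty$. They are $C^2$ functions, and $M^+-M^-=\partial_\theta\cL$. Let $v_1^\pm$ be the sum and the difference of the $q$ and $p$ components of $v_1$. For $s\ge0$ we have $\dot v_1^-=-v_1^-+\Ot_1(1)$, because $1-\cos q=O(e^{-2s})$ along $w^+$. Also $dP(w^+)=4e^{-s}(1,1)+O(e^{-3s})$. These facts, and their analogues for $s\le0$, give
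\[
v_1^\mp=\Ot_1(1),\qquad v_1^\pm=\pm\tfrac14e^{|s|}(u-M^\pm)+\Ot_1(1)\qquad\hbox{for }\pm s\ge0 .
\]

Along $w^+$, modulo $2\pi$ and up to $O(e^{-3|s|})$, the pair $(q-p,q+p)$ equals $(-8e^{-s},0)$ for $s\ge0$ and $(0,8e^s)$ for $s\le0$. We evaluate at $s=\pm T/2-\theta$. Since $\sigma\le1/5$, both $\mu^2/\delta^3$ and $\mu/\delta$ are $O(\mu^\sigma)$. By (\ref{first}),
\begin{gather}
\xi'=-8e^\theta+\Ot_1(\mu^\sigma),\qquad\eta=8e^{-\theta}+\Ot_1(\mu^\sigma),\label{out}\\
u-M^+=4e^\theta\frac{\delta^2}\mu\eta'+\Ot_1(\mu^\sigma),\qquad u-M^-=-4e^{-\theta}\frac{\delta^2}\mu\xi+\Ot_1(\mu^\sigma),\qquad\zeta_0=z+\Ot_1(\mu),\label{in}\\
\zeta(T/2)=z+\mu\big(X_\Phi-X_{\cL(\cdot,\theta)}\big)(\zeta_0)+\Ot_1(\mu^{1+\sigma}).\label{centre}
\end{gather}
Given $(\xi,z,\eta')$, we regard (\ref{in}) as a system for $(\zeta_0,\theta,u)$. As $\delta^2/\mu=O(\mu^\sigma)$, it is an $\Ot_1(\mu^\sigma)$ perturbation of the system $\zeta_0=z$, $u=M^+$, $\partial_\theta\cL=0$. The latter has a non-degenerate solution with $\theta=\theta_a(z)$. The Implicit Function Theorem gives a solution of (\ref{in}) with $\zeta_0=z+\Ot_1(\mu)$ and $\theta=\theta_a(z)+\Ot_1(\mu^\sigma)$, now as functions of $(\xi,z,\eta')$. At $\theta=\theta_a$ we have $X_{\cL(\cdot,\theta)}=X_{\Gamma_a}$. So (\ref{out}) and (\ref{centre}) give (\ref{cross}).

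For $a=0$ we replace $w^+$ by $0$ and shoot from $\theta=0$, with $v^\pm(0)=u^\pm$. Formula (\ref{first}) still holds. Now $\dot v_1^\pm=\pm v_1^\pm+Y^\pm$, where $Y^\pm$ are the sum and the difference of the components of $Y(\zeta_0,0,s)$. Hence, for $\pm s\ge0$,
\[
v_1^\mp=\Ot_1(1),\qquad v_1^\pm=e^{|s|}(u^\pm-M_0^\pm)+\Ot_1(1),\qquad M_0^\pm(\zeta_0):=-\int_0^{\pm\infty}e^{-|s'|}\,Y^\pm\,ds'.
\]
The boundary conditions read $u^\pm=M_0^\pm+\Ot_1(\mu^\sigma)$ and $\zeta_0=z+\Ot_1(\mu)$, and they are solved in the same way. We obtain $\xi',\eta=\Ot_1(\mu^\sigma)$, and (\ref{centre}) holds without the term $X_\cL$.
\end{pf}

\end{document}
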